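\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Nodal domains can be packed optimally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu(\phi_k)$ be the number of nodal domains of the $k$-th Laplacian eigenfunction on a closed Riemannian manifold of dimension $n\geq 3$. We identify the sharp form of Pleijel's theorem:
$$ \limsup_{k\to\infty} \frac{\nu(\phi_k)}{k} \leq \frac{(2\pi)^n}{\omega_n}\, D_n, $$
where $D_n$ is the optimal density of a packing of $\R^n$ by open sets with first Dirichlet eigenvalue less than $1$. The inequality is elementary. The main result is that every closed manifold of dimension $n \geq 3$ carries a smooth metric for which it is an equality. In particular, boxes are not extremal, and the Riemannian analogue of Polterovich's conjecture fails in every dimension $n\geq 3$. The proof shows that the shape of an eigenfunction at the scale of the wavelength can be prescribed on almost all of the manifold at once.
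\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction.}
By Sturm's oscillation theorem, the zeros of the $k$-th eigenfunction of an interval cut it into exactly $k$ pieces. In higher dimensions this suggests two questions: how large is the zero set, and into how many pieces does it cut the space? Steinerberger \cite{stein}, starting from Arnold's remark that Sturm theory has no higher-dimensional counterpart, studied the first question for functions orthogonal to all low frequencies. For single eigenfunctions it is the subject of Yau's conjecture, whose lower bound was proved by Logunov \cite{logunov}. This paper is about the second question.

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n$, and let $\phi_1,\phi_2,\dots$ be a real orthonormal basis of eigenfunctions, $-\Delta\phi_k=\lambda_k\phi_k$, in increasing order of the eigenvalues. Write $\nu(\phi)$ for the number of components of $\{\phi\neq0\}$. Courant's theorem gives $\nu(\phi_k)\leq k$. Pleijel \cite{pleijel}, and B\'erard and Meyer \cite{bm} on manifolds, showed that a fixed proportion is lost when $n \geq 2$:
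\begin{equation}\label{eq:pleijel}
\limsup_{k\to\infty}\frac{\nu(\phi_k)}{k}\leq \frac{(2\pi)^n}{\omega_n^2\, j_{n/2-1}^{\,n}}<1.
\end{equation}
Here $\omega_n$ is the volume of the unit ball and $j_\alpha$ is the first positive zero of the Bessel function $J_\alpha$. The best constant in \eqref{eq:pleijel} measures how much of Sturm's count can survive.

The proof of \eqref{eq:pleijel} compares each nodal domain with a ball. Balls do not tile, and Bourgain \cite{bourgain} and Steinerberger \cite{stein2} used this to lower the planar constant by a very small amount; see Donnelly \cite{donnelly} for manifolds. Such arguments only use that nodal domains are disjoint sets with a given first eigenvalue, so they cannot go beyond an optimal partition problem \cite{cl,hh}. One expects the truth to be smaller, since nodal domains must also alternate in sign and fit together into one smooth function. A honeycomb, for example, is not a nodal pattern. Polterovich \cite{polt} conjectured that the sharp constant for planar domains is $2/\pi$, the value given by the checkerboard patterns of a rectangle. The value for $n$-dimensional boxes (see Bobkov \cite{bobkov}) is
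$$ \beta_n=\frac{2^n}{\omega_n\, n^{n/2}}. $$
We show that for smooth metrics in dimension $n\geq3$ this expectation is wrong: packing is the only obstruction.

\subsection{The Main Result.}
Let $\mu(\Omega)$ denote the first Dirichlet eigenvalue of an open set $\Omega\subset\R^n$. Let $N(L)$ be the largest number of pairwise disjoint open sets $\Omega\subset(0,L)^n$ with $\mu(\Omega)<1$, and put
$$ D_n=\sup_{L>0}\frac{N(L)}{L^n},\qquad \gamma_n=\frac{(2\pi)^n}{\omega_n}\,D_n. $$
By the Faber--Krahn inequality, $\gamma_n$ is at most the constant in \eqref{eq:pleijel}.

\begin{theorem}[Main result]\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\geq3$. For every smooth metric on $M$,
$$ \limsup_{k\to\infty}\frac{\nu(\phi_k)}{k}\leq\gamma_n, $$
and there is a smooth metric on $M$ for which equality holds, for every choice of eigenbasis. If $M=\mathbb S^n$, this metric can be taken arbitrarily $C^\infty$-close to the round one.
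\end{theorem}

\noindent\textit{Comments.}

\smallskip
\textbf{1.} The upper bound is the familiar comparison with optimal partitions (see \cite{hh} for the plane). The content of the theorem is that it is attained. The numerical value of $D_n$ is not known; finding it is a Euclidean packing problem in which manifolds and high frequencies no longer appear.

\smallskip
\textbf{2.} Cubes are not an optimal packing. Hence the box constant is exceeded, by a factor that is exponential in the dimension.

\begin{corollary}\label{cor}
Every closed connected manifold of dimension $n\geq3$ has a smooth metric with
$$ \limsup_{k\to\infty}\frac{\nu(\phi_k)}{k}\geq (1.04)^{\lfloor n/2\rfloor}\,\beta_n. $$
\end{corollary}

\textbf{3.} The sign condition is avoided as follows. The nodal domains that we count are all positive, and they are separated by thin walls. Inside the walls the eigenfunction may be huge and may oscillate far below the wavelength.

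\smallskip
\textbf{4.} The construction needs $n\geq3$ and uses non-analytic perturbations of the metric. It does not settle Polterovich's planar conjecture, or the corresponding question for Euclidean domains.

\subsection{Prescribing the local picture.}
Theorem \ref{thm:main} comes from a stronger statement. At the scale of the wavelength, an eigenfunction approximately solves $\Delta v+v=0$ in $\R^n$. We can choose $v$, and have this choice respected nearly everywhere. Tangent spaces are identified with $\R^n$ by arbitrary linear isometries.

\begin{theorem}\label{thm:local}
Let $M$ be as above. There is a nonempty family $\G$ of smooth metrics on $M$, containing the round metric if $M=\mathbb S^n$, such that for every $g\in\G$ and $\delta>0$ there is $\Lambda>1$ with the following property.

Let $R\geq1$, let $v$ be a real solution of $\Delta v+v=0$ on $\R^n$, and let $\eta>0$. Every $C^\infty$-neighborhood of $g$ contains metrics $g'\in\G$ with an arbitrarily large simple eigenvalue $h^{-2}$, whose eigenfunction $u$ satisfies
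$$ \big|a_i\,u(\exp_{x_i}(hy))-v(y)\big|\leq\eta\qquad\text{for }|y|\leq r_i/h. $$
Here $a_i>0$ and $Rh\leq r_i\leq\Lambda Rh$, and the balls $B(x_i,r_i)$ are disjoint with total volume at least $(1-\delta)\vol(M)$. Balls, volumes and exponential maps refer to $g$.
\end{theorem}

It is essential that $\Lambda$ does not depend on $R$ or $v$.

On spheres and tori, the shape of eigenfunctions has been prescribed in one ball of wavelength size by Enciso, Peralta-Salas and Torres de Lizaur \cite{ept}. Runge approximation is a standard way of designing nodal sets, see for example \cite{cs}. The closest earlier constructions are the counterexamples to the upper bound in Yau's conjecture \cite{oa1,oa2}, which also produce one smooth metric with a sequence of anomalous eigenfunctions. We claim no novelty for the general scheme of superposing wave packets beneath a corrugated envelope, absorbing the error in the metric, and iterating. Its ingredients go back to Gaussian beams \cite{ralston}, Nash's corrugations \cite{nash}, and counterexamples to unique continuation \cite{plis}. What Theorem \ref{thm:local} needs in addition is an envelope that is very steep at the scale of the wavelength and whose basins fill almost the whole manifold. No result of \cite{oa1,oa2} is used.

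\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}
The upper bound follows by localization. For the lower bound we realize a good packing by one solution of the Helmholtz equation and apply Theorem \ref{thm:local}. We use the Lax--Malgrange theorem \cite{lax,malgrange}: if $K\subset\R^n$ is compact with connected complement, then every solution of $\Delta v+v=0$ near $K$ is a uniform limit on $K$ of solutions defined on all of $\R^n$.

\begin{lemma}\label{lem:runge}
Let $\Omega_1,\dots,\Omega_m\subset\R^n$, $n\geq3$, be disjoint bounded open sets with $\mu(\Omega_i)<1$. There are open sets $G_i\Subset\Omega_i$ and a real solution $v$ of $\Delta v+v=0$ on $\R^n$ that is negative on each $\partial G_i$ and positive at some point of each $G_i$.
\end{lemma}

\begin{proof}
Choose $f_i\in C_c^\infty(\Omega_i)$ with Rayleigh quotient less than $1$, and a smoothly bounded compact set $K\subset\bigcup\Omega_i$ containing their supports. Join the finitely many components of $\R^n\setminus K$ by line segments. Segments have zero capacity since $n\geq3$. We may therefore assume that the $f_i$ vanish near them, and remove thin open tubes around them from $K$. Now $\R^n\setminus K$ is connected.

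Take a thin smooth neighborhood of $K$ and fill in the bounded components of its complement. This gives a smoothly bounded open set $G$ with $K\subset G\Subset\bigcup\Omega_i$ and $\R^n\setminus\overline G$ connected. The sets $G_i=G\cap\Omega_i$ satisfy $\mu(G_i)<1$. After a dilation by a factor close to $1$, none of them has $1$ as a Dirichlet eigenvalue.

Solve $\Delta v+v=0$ in $G_i$ with $v=-1$ on $\partial G_i$. If $f\geq0$ is a first Dirichlet eigenfunction of $G_i$, then Green's formula gives
$$ (1-\mu(G_i))\int_{G_i}vf=\int_{\partial G_i}|\nabla f|>0. $$
So $v$ is positive somewhere in $G_i$. Remove a thin collar from each $G_i$ and apply the Lax--Malgrange theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $C$ depends only on $n$, and $h=\lambda_k^{-1/2}$. Weyl's law reads $k\sim(2\pi)^{-n}\omega_n\vol(M)h^{-n}$.

\smallskip
\textit{Upper bound.} Fix $\delta>0$. Cover $M$ by finitely many charts in which $g$ is within a factor $1+\delta$ of the Euclidean metric, and whose total volume is at most $(1+\delta)\vol(M)$. Combine a quadratic partition of unity for this cover with a periodic one in each chart. For large $L$ and small $h$ we obtain at most $(1+C\delta)\vol(M)(Lh)^{-n}$ functions $\chi_i$, supported in coordinate cubes $Q_i$ of side $(L+\sqrt L)h$, with
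$$ \sum\chi_i^2=1,\qquad\sum|\nabla\chi_i|^2\leq\delta h^{-2}. $$
For each nodal domain $\Omega$ of $\phi_k$,
$$ \sum_i\int_\Omega|\nabla(\chi_i\phi_k)|^2=\int_\Omega|\nabla\phi_k|^2+\sum_i\int_\Omega|\nabla\chi_i|^2\phi_k^2\leq\frac{1+\delta}{h^2}\sum_i\int_\Omega(\chi_i\phi_k)^2. $$
Hence $\mu(\Omega\cap Q_i)<(1+C\delta)h^{-2}$ for some $i$. By scaling, each cube accounts in this way for at most $(1+C\delta)D_nL^n$ nodal domains. Thus $\nu(\phi_k)\leq(1+C\delta)D_n\vol(M)h^{-n}$, and Weyl's law gives the claim.

\smallskip
\textit{Equality.} Fix $g\in\G$ and $\delta>0$, and take $\Lambda$ from Theorem \ref{thm:local}. Choose $L$ with $N(L)\geq(1-\delta)D_nL^n$ and repeat the corresponding packing periodically. Take $R$ so large that every ball $B(0,r)$ with $r\geq R$ contains at least $(1-2\delta)D_n\omega_nr^n$ of the sets. Apply Lemma \ref{lem:runge} to the sets contained in $B(0,\Lambda R)$. Then apply Theorem \ref{thm:local} to the resulting $v$, with $\eta$ small enough to preserve the strict signs in the lemma.

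Every copy of a set $G_j$ in one of the balls $B(x_i,r_i)$ contains a nodal domain of $u$. Therefore
$$ \nu(u)\geq(1-C\delta)D_n\vol(M)h^{-n}. $$
We may take $g'$ within a factor $1+\delta$ of $g$. By the min-max principle and Weyl's law for $g$, the index $k$ of the eigenvalue $h^{-2}$ of $g'$ is then as large as we like and satisfies $\nu(u)\geq(1-C\delta)\gamma_nk$.

The eigenvalue is simple, and our count rests on strict inequalities on compact sets. So for all metrics near $g'$, the $k$-th eigenvalue is simple and $\nu(\phi_k)\geq(1-C\delta)\gamma_nk$. Since $g'\in\G$, we can repeat the argument inside this neighborhood with a smaller $\delta$ and a larger $k$. We obtain nested closed balls of metrics, with radii tending to zero for a complete distance defining the $C^\infty$ topology. Their common point is the required metric.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
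The eigenfunction will have size about $e^{W/h}$, and it helps to think of $W$ as a landscape. If $W$ satisfies a weak convexity condition, then it can be touched from below at each point by the logarithmic amplitude of a localized approximate solution. In dimension at least three this condition survives corrugation. Corrugating about $\log(1/h)$ times makes the slope at most points as large as $h^{-\varepsilon}$.

We then create basins of the size of a wavelength and fill each one with a constant multiple of $v$, like a lake. The shores are so steep that this function dominates everything else inside the lake and can be cut off at negligible cost just outside. Finally, the errors are absorbed in the metric.

We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$.

\step{Step 1. The family $\G$.}
For a smooth function $F$ with $\nabla F\neq0$, define its \emph{margin} by
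$$ m(F)=\max_{\xi\perp e,\ |\xi|=1}\Big[\theta\,\nabla^2F(e,e)+\nabla^2F(\xi,\xi)\Big],\qquad e=\frac{\nabla F}{|\nabla F|},\quad\theta=\frac{|\nabla F|^2}{1+|\nabla F|^2}. $$
On the round sphere $\mathbb S^n\subset\R^{n+1}$ let $\rho=|x_1+ix_2|$. For $0<\rho<1$ we have $|\nabla\rho|^2=1-\rho^2$ and $\nabla^2\rho(e,e)=-\rho$, while $\nabla^2\rho(\xi,\xi)=(1-\rho^2)/\rho$ in the angular direction of $x_1+ix_2$. Hence
$$ m(\rho/2)\geq\tfrac12(1-\rho^2)\big(\rho^{-1}-\rho/4\big)>0. $$
Let $\G$ consist of the smooth metrics with the following two properties.
\begin{itemize}
\item Some open subset of $M$, the \emph{tube}, is isometric to $\{\rho>\rho_0\}\subset\mathbb S^n$ for some $\rho_0\in(0,1)$.
\item There is a Lipschitz function $W_0$ on $M$, equal to $\rho/2$ on the tube and smooth outside a closed null set. Near each point off the circle $\{\rho=1\}$, it is the maximum of finitely many smooth functions with nonzero gradient and positive margin.
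\end{itemize}
By compactness, $\G$ is stable under $C^1$-small smooth perturbations supported in a fixed compact set disjoint from the circle. The tube may shrink.

The round metric belongs to $\G$. Take $W_0=\rho/2$, replaced on $\{\rho\leq8c\}$ by $\max(\rho/2,\ x_1/4+x_2^2+c)$ for a small $c>0$.

For general $M$, embed a tube in a chart. Extend $\rho/2$ from a smaller tube to a smooth function $f_0$ which, outside that tube, takes smaller values and is Morse without local maxima. This is possible because a connected compact manifold with nonempty boundary can be built from its boundary without $0$-handles \cite[Theorem 8.1]{milnor}. Near each of these critical points choose coordinates with $f_0=\text{const}+z_1^2+\sum_{j>1}\pm z_j^2$. Let $g_0$ be a metric that is Euclidean in these coordinates and round on the tube.

Obtain $f$ from $f_0$ by adding $c\chi(z)|z_1|$ near each such point, where $\chi\geq0$ is a cutoff equal to $1$ near $0$. For small $c>0$, every active branch of $f$ has $\nabla f\neq0$ and $\langle\nabla f,\nabla f_0\rangle\geq0$ off the circle. Fix $t_0<1/2$ close to $1/2$. Let $A(t)\geq0$ be smooth, zero near $1/2$, and equal to a large constant for $t\leq t_0$. Define $U$ and $\Psi$ by $U'=A$ and $\Psi'=e^U$, with $U=0$ and $\Psi(t)=t$ near $1/2$. Set
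$$ g=e^{2U(f_0)}g_0,\qquad W_0=\Psi(f). $$
The margin of a branch of $W_0$ is a positive multiple of
$$ \max_\xi\big[\theta\nabla^2f(e,e)+\nabla^2f(\xi,\xi)\big]+\theta A(f)|\nabla f|^2+(1-\theta)A(f_0)\langle\nabla f,\nabla f_0\rangle. $$
Here everything refers to $g_0$, except that $\theta$ is computed from $|\nabla W_0|_g=e^{U(f)-U(f_0)}|\nabla f|\geq|\nabla f|$. On $\{f_0\leq t_0\}$, both $\theta$ and $|\nabla f|$ are bounded below independently of $A$, so the expression is positive for large $A$. On $\{t_0<f_0<1/2\}$ it is at least $m(\rho/2)$. Thus $g\in\G$.

\smallskip
From now on fix $g\in\G$, a finite atlas in which $g$ has uniform bounds, and a small $\delta>0$. It suffices to cover all but $C\delta$ of the volume, with $C$ depending only on $g$ and the atlas. We shrink the tube so that its volume is less than $\delta$, and fix $\rho_0<\rho_1<\dots<\rho_5<1$. Adding a constant to $W_0$, we arrange that $\log\rho-W_0$, which is strictly increasing in $\rho$, vanishes at $\rho_2$.

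\step{Step 2. One corrugation.}
Let $Q$ be a closed coordinate cube with side $\ell$ and center $x_Q$. Let $F$ be a function on $M$, smooth near the doubled cube $2Q$, with \emph{slope} $p=|\nabla F(x_Q)|>0$. We call $(Q,F)$ a \emph{cell of quality $\sigma$} if, on $2Q$,
\begin{equation}\label{eq:cell}
\ell\leq\sigma^{2/3},\qquad\frac{\ell\,|\nabla^2F|}{p}\leq\sigma^{2/3},\qquad\frac{\ell^2|\nabla^3F|}{p}\leq\sigma^{7/6},\qquad\frac{\ell\,m(F)}{p}\geq\sigma.
\end{equation}

\begin{lemma}\label{lem:corr}
There are $\sigma_0,c>0$ with the following property. For every cell of quality $\sigma\leq\sigma_0$ there are a smooth $\psi\geq0$, supported in the interior of $Q$, and a partition of $Q$ into good and bad subcubes, such that $F'=F+\psi$ satisfies:
\begin{enumerate}
\item[(a)] $p/2\leq|\nabla F'|\leq2p$ on $2Q$, and the mean of $\log|\nabla F'|-\log|\nabla F|$ over $Q$, for Lebesgue measure in the chart, is at least $c\sigma^{4/3}$.
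\item[(b)] The good cubes have side $\asymp\sigma^{3/5}\ell$ and fill at least $999/1000$ of $Q$. With $F'$, they are cells of every quality in $[\sigma,\sigma^{4/5}]$.
\item[(c)] The bad cubes have side $\asymp\sigma^{11/4}\ell$. With $F'$, they are cells of every quality in $[\sigma^4,\sigma^{3.8}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Measure lengths in units of $\ell$ and functions in units of $p\ell$, keeping the original meaning of $\theta$. Then $Q$ is a unit cube and the Christoffel symbols are $O(\sigma^{2/3})$. Let $e,\xi$ realize the margin at $x_Q$. Since $n\geq3$, there is a linear function $L$ of the coordinates whose gradient at $x_Q$ is a unit vector orthogonal to both $e$ and $\xi$.

Fix a smooth $1$-periodic function $H\geq0$ with $H''=1$ outside an interval of length $10^{-4}$ in each period. Fix a cutoff $\chi\geq0$, supported in the interior of $Q$ and equal to $1$ on a concentric cube of volume $1-10^{-4}$. Put
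$$ \psi=\sigma^{7/6}\,\chi\,H(\sigma^{-1/2}L). $$
Then
\begin{align*}
d\psi&=\sigma^{2/3}\chi H'\,dL+O(\sigma^{7/6}),\\
\nabla^2\psi&=\sigma^{1/6}\chi H''\,dL\otimes dL+\sigma^{2/3}H'\,(dL\otimes d\chi+d\chi\otimes dL)+O(\sigma^{7/6}).
\end{align*}
Thus, on $2Q$, the direction $e'$ of $\nabla F'$ is $e+O(\sigma^{2/3})$, and $\theta$ changes by $O(\sigma^{2/3})$. Choose a unit vector $\xi'=\xi+O(\sigma^{2/3})$ orthogonal to $e'$. Both $dL(e')$ and $dL(\xi')$ are $O(\sigma^{2/3})$, so $\nabla^2\psi=O(\sigma^{7/6})$ on the plane they span. Together with \eqref{eq:cell}, this gives on $2Q$
\begin{equation}\label{eq:all}
|\nabla^2F'|\lesssim\sigma^{1/6},\qquad|\nabla^3F'|\lesssim\sigma^{-1/3},\qquad m(F')\geq\sigma-O(\sigma^{7/6}).
\end{equation}
In the open region where $\chi=1$ and $H''=1$ we have more:
\begin{equation}\label{eq:good}
\nabla^2F'=\sigma^{1/6}dL\otimes dL+O(\sigma^{2/3}),\qquad|\nabla^3F'|\lesssim1,\qquad m(F')\gtrsim\sigma^{1/6}.
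\end{equation}
For the last inequality, test with a unit vector orthogonal to $e'$ and close to $\nabla L$.

Divide $Q$ into equal cubes of side $\asymp\sigma^{3/5}$, and call one good if its double lies in this region. Since $\sigma^{3/5}\ll\sigma^{1/2}\ll1$, the good cubes fill the required proportion. Divide the others into cubes of side $\asymp\sigma^{11/4}$. By \eqref{eq:all} and \eqref{eq:good}, the last three quantities in \eqref{eq:cell} are
\begin{align*}
&\lesssim\sigma^{23/30},&&\lesssim\sigma^{6/5},&&\gtrsim\sigma^{23/30}&&\text{for good cubes},\\
&\lesssim\sigma^{35/12},&&\lesssim\sigma^{31/6},&&\gtrsim\sigma^{15/4}&&\text{for bad cubes}.
\end{align*}
The condition on the side is clear, so (b) and (c) hold if $\sigma_0$ is small.

For (a), note that $\langle\nabla F,\nabla\psi\rangle=O(\sigma^{7/6})$. Taylor's formula gives
$$ \log|\nabla F'|-\log|\nabla F|=\frac{\langle\nabla F,\nabla\psi\rangle}{|\nabla F|^2}+\frac{|\nabla\psi|^2}{2|\nabla F|^2}+O(\sigma^2). $$
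After an integration by parts, the first term has mean $O(\sigma^{2/3}\sigma^{7/6})$. The second has mean $\gtrsim\sigma^{4/3}$.
\end{proof}

\step{Step 3. Iteration.}
Put $\sigma_k=\sigma_0^{(5/4)^k}$. Each cell below is assigned a \emph{level} $k$ and has quality $\sigma_k$. As $3.8<(5/4)^6<4$, Lemma \ref{lem:corr} splits a cell of level $k$ into good children of level $\max(k-1,0)$ and bad children of level $k+6$.

Choose finitely many disjoint coordinate cubes, away from the tube and from the singular set of $W_0$, which cover all but $2\delta$ of the volume. Divide them into cubes of side $\asymp\sigma_k^{5/6}$. For large $k$ these are cells of level $k$, with $F=W_0$.

Repeated application of Lemma \ref{lem:corr} produces an infinite tree of cells. The function attached to a cell is $W_0$ plus the perturbations $\psi$ of its strict ancestors. To \emph{stop} the tree is to choose a finite partition of the initial cubes into cells of the tree, called terminal.

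\begin{lemma}\label{lem:stop}
There are $\varepsilon,c,C,K>0$ and arbitrarily large $t$ for which the tree can be stopped so that the following holds.
\begin{enumerate}
\item[(a)] Every terminal cell satisfies
$$ c\leq p\leq e^{Ct},\qquad p\ell\geq e^{-(1-\varepsilon)t},\qquad\sigma\geq e^{-C\sqrt t}. $$
\item[(b)] The terminal cells with level at most $K$ and $ce^{-t}\leq\ell\leq e^{-t}$ cover a proportion at least $1-\delta$ of the initial cubes.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick a point of the initial cubes at random, using normalized Lebesgue measure. Let $k_j$, $p_j$ and $\ell_j=e^{-t_j}$ be the level, slope and side of the cell of generation $j$ containing it. Let $Y_j$ be the mean of $\log|\nabla F|$ over this cell, so that $Y_j=\log p_j+O(1)$. Write $\mathbb E_j$ for expectation given this cell. Lemma \ref{lem:corr} yields
\begin{gather}
\mathbb E_j(k_{j+1}-k_j)\leq-0.99+\mathbf 1_{k_j=0},\qquad\mathbb E_j(Y_{j+1}-Y_j)\geq c\,\mathbf 1_{k_j=0},\label{eq:drift}\\
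\mathbb E_j\,2^{k_{j+1}}\leq0.6\cdot2^{k_j}+1,\qquad1\leq t_{j+1}-t_j\leq C(5/4)^{k_j}.\label{eq:moment}
\end{gather}
Both $k_j$ and $Y_j$ have bounded increments, so the strong law for martingales applies. Since $k_j\geq0$, the first inequality in \eqref{eq:drift} shows that $\{j:k_j=0\}$ almost surely has lower density at least $0.99$. The second then gives $\liminf Y_j/j\geq2c_1$ almost surely, for a constant $c_1>0$. Hence there is $c_2>0$ such that, with probability at least $1-\delta/4$,
\begin{equation}\label{eq:growth}
p_j\geq c_2e^{c_1j}\qquad\text{for all }j.
\end{equation}

By \eqref{eq:moment} we have $\mathbb E\,2^{k_j}\leq C$ and $\mathbb E\,t_j\leq C(j+1)$. For a small fixed $a>0$ and all large $t$, Markov's inequality therefore gives $t_{\lceil at\rceil}\leq t/2$ with probability at least $1-\delta/4$. Also, since $(5/4)^3<2$, the probability that $(5/4)^{k_j}>\sqrt t$ for some $j\leq t$ is $O(t^{-1/2})$.

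Let $\varepsilon=\min(1/8,c_1a/4)$. Call a cell \emph{safe} if
$$ p\geq c_2,\qquad p\ell\geq e^{-(1-2\varepsilon)t},\qquad(5/4)^k\leq\sqrt t. $$
We may assume that the initial cells are safe. Stop at the first cell that is unsafe or has $\ell\leq e^{-t}$. Each terminal cell has a safe parent and generation at most $t+1$. This gives (a) for large $t$.

With probability at least $1-3\delta/4$, all cells with $\ell_j>e^{-t}$ containing our point are safe. Indeed, combine \eqref{eq:growth} with $\ell_j\geq e^{-t/2}$ if $j\leq at$, and with $\ell_j>e^{-t}$ otherwise. In this event the terminal cell has generation $j(t)+1$, where $t_{j(t)}<t\leq t_{j(t)+1}$. Finally, for large $T$,
$$ \int_T^{2T}\mathbb P(k_{j(t)}>K')\,dt\leq\sum_{j\leq2T}\mathbb E\big[(t_{j+1}-t_j)\mathbf 1_{k_j>K'}\big]\leq CT(5/8)^{K'}. $$
So for a large fixed $K'$ there is $t\in[T,2T]$ with $\mathbb P(k_{j(t)}>K')\leq\delta/4$. The children of a cell of level at most $K'$ have level at most $K'+6$, and sides comparable to that of their parent. This proves (b).
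\end{proof}

\step{Step 4. Lakes.}
We continue inside the cells of Lemma \ref{lem:stop}(b), for a number of generations that is bounded independently of $t$. All cells that occur will therefore have $\ell\asymp e^{-t}$ and $p\gtrsim e^{\varepsilon t}$. We keep using Lemma \ref{lem:corr}, except on good children of cells of level $0$. On such a child $(Q,F)$ we do the following instead.

Use the units $\ell$ and $p\ell$ again, and normal coordinates $z$ at $x_Q$. In these units the metric tends to the Euclidean one as $t\to\infty$. Recall that, in Lemma \ref{lem:corr}, $\nabla L$ is orthogonal to the new gradient up to $O(\sigma_0^{2/3})$. By \eqref{eq:good}, we can thus rotate the coordinates so that
$$ \partial_1F(0)=0,\qquad\nabla^2F=b\,dz_1\otimes dz_1+O(b\,\sigma_0^{1/2})\ \text{ on }2Q,\qquad b\asymp\sigma_0^{23/30}. $$
Having taken $\sigma_0$ small, the trace of $\nabla^2F$ on every $2$-plane containing $\partial_1$ is at least $b/2$. Let $\chi\geq0$ be a fixed cutoff, supported inside $Q$ and equal to $1$ near $0$. For a small $\tau>0$, independent of $t$, put
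$$ \psi=\tau\chi(z)\Big(\log_+\frac{|z|}{\tau^2}+|z_1|\Big). $$
Locally, $F+\psi$ is the maximum of at most four smooth branches. We claim that, for large $t$, each branch has gradient at least $\tau/2$ and margin at least $b/4$ wherever it is active.

For $|z|\geq3\tau$, the gradient of the added term is at most $1/3+O(\tau\log(1/\tau))$, while $|\nabla F|$ is close to $1$. For $|z|\leq3\tau$, consider a branch containing $\pm z_1$, at a point where $\pm z_1\geq0$. Its derivative in the direction $\pm\partial_1$ is at least $\tau-O(b\tau)$, because the logarithm contributes with the right sign. This proves the gradient bound.

For the margin, choose a $2$-plane containing $\partial_1$ and the gradient of the branch. The Euclidean Hessian of $\log|z|$ has eigenvalues $|z|^{-2}(-1,1,\dots,1)$, so its trace on every $2$-plane is nonnegative. Where $\chi\neq1$, the Hessian of the added term is $O(\tau\log(1/\tau))$. So the Hessian of the branch has trace at least $b/3$ on our plane. Since $p\to\infty$ we have $\theta\to1$, and the claim follows.

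We call the ball $\{|z|<\tau^{3/2}\}$ a \emph{lake}. On it,
$$ F+\psi=F(0)+\tau\log_+(|z|/\tau^2)+O(\tau^{3/2}). $$
Define its \emph{height} to be $F(0)+\tau\log((1-2\delta)\tau^{-1/2})$. If $\tau$ is small in terms of $\delta$, then $F+\psi$ lies at least $\delta\tau/2$ below this height for $|z|\leq(1-3\delta)\tau^{3/2}$. It lies at least $\delta\tau/2$ above it for $(1-\delta)\tau^{3/2}\leq|z|\leq\tau^{3/2}$.

Divide $Q$ into cubes of relative side $\asymp\sigma_{k}^{5/6}$, for a large fixed $k$, and retain those whose doubles meet neither the closed lake nor $\{z_1=0\}$. By the claim, they are cells of level $k$ for $F+\psi$, and we continue with them. The rest of $Q$ is left alone. For large $k$, the part that is left alone and is not in the lake has at most $\delta$ times the measure of the lake.

Follow a random point again. By \eqref{eq:drift}, the expected waiting time until it next lies in a cell receiving a lake is bounded. In each such cell it falls into the lake with a probability that is bounded below, and it is otherwise abandoned with at most $\delta$ times that probability. The expected duration is therefore bounded. Stopping after a bounded number of generations, we obtain disjoint lakes covering a proportion at least $1-2\delta$ of each cell of Lemma \ref{lem:stop}(b).

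\smallskip
Let $W$ be the sum of $W_0$ and all the perturbations $\psi$ that were used. Write the lakes as $B(x_i,s_i)$, with heights $w_i$ in the original units, and put $r_i=(1-3\delta)s_i$. The balls $B(x_i,r_i)$ cover all but $C\delta$ of the volume, and $c_3e^{-t}\leq r_i\leq C_3e^{-t}$. Set $\Lambda=2C_3/c_3$. Nothing so far depends on $R$ or $v$.

Given $R$, choose for each of our large values of $t$ an integer $d$ such that
$$ \lambda=h^{-2}=d(d+n-1),\qquad\frac{c_3e^{-t}}{2R}\leq h\leq\frac{c_3e^{-t}}{R}. $$
Then $Rh\leq r_i\leq\Lambda Rh$. Put $M'=M\setminus\{\rho>\rho_3\}$. After decreasing $\varepsilon$, we have the following properties for small $h$ in this sequence.

\begin{enumerate}
\item[(W1)] $W=W_0$ on the tube, and $W$ has Lipschitz constant at most $h^{-C}$.
\item[(W2)] For each $x\in M'$ there are $r\leq1$, less than the injectivity radius, and a smooth $F\leq W$ on $B(x,r)$ with $F(x)=W(x)$. With $p=|\nabla F(x)|$ and $\omega=e^{-C\sqrt{\log(1/h)}}$, they satisfy
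\begin{gather*}
c\leq p\leq h^{-C},\qquad pr\geq h^{1-\varepsilon},\\
r|\nabla^2F|+r^2|\nabla^3F|\leq Cp,\qquad r\,m(F)(x)\geq\omega p.
\end{gather*}
\item[(W3)] $W\leq w_i-h^{1-\varepsilon}$ on $B(x_i,r_i)$, and $W\geq w_i+h^{1-\varepsilon}$ on $B(x_i,s_i)\setminus B(x_i,(1-\delta)s_i)$.
\end{enumerate}

To check (W2), recall that every perturbation is nonnegative and supported in the interior of its cube. The function attached to a terminal cell therefore equals $W$ on that cell and lies below $W$ \emph{everywhere}. For $x$ in such a cell we use this function, with $r\asymp\ell$. At a point left alone when a lake was made, we use an active branch of $F+\psi$, again with $r\asymp\ell$. Outside the initial cubes we use an active branch of $W_0$, with $r\asymp1$. The Lipschitz bound follows from the bounds on the slopes. Property (W3) holds because $p\ell\gtrsim e^{-(1-\varepsilon)t}$ and lakes are never modified again.

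\step{Step 5. Wave packets.}
Fix a large integer $s$. From now on implicit constants, and the required smallness of $h$, may depend on $s$. The \emph{exponents} $C$ and $C_j$ do not. Write $\mathcal Ju=(u,\nabla u)$.

\begin{lemma}\label{lem:packet}
For each $x\in M'$ there are smooth real functions $U_0,\dots,U_n$, supported within distance $o(1)$ of $x$, such that for $j\leq s$
$$ |\nabla^jU_k|\lesssim h^{-C_j}e^{W/h},\qquad|\nabla^j(\Delta+\lambda)U_k|\leq h^se^{W/h}. $$
The matrix with columns $e^{-W(x)/h}\mathcal JU_k(x)$ has an inverse of norm $\lesssim h^{-C}$.
\end{lemma}

\begin{proof}
Take $F,r,p$ from (W2), and use the coordinates $y\mapsto\exp_x(ry)$ and the metric $\hat g=r^{-2}g$. Put $N=pr/h\in[h^{-\varepsilon},h^{-C}]$ and $\kappa=1/p\lesssim1$. Then $r^2(\Delta+\lambda)=\Delta_{\hat g}+N^2\kappa^2$, and
$$ \frac{F-F(x)}h=N\Big(e\cdot y+\tfrac12A(y,y)+O(|y|^3)\Big),\qquad|A|\lesssim1. $$
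The margin condition gives a unit vector $\xi\perp e$ with $A(e,e)+(1+\kappa^2)A(\xi,\xi)\geq\omega$.

Let $a$ be one of the $n+1$ vectors $e$ and $e+N^{-3/4}e_k$, where $e_1,\dots,e_n$ is the standard basis. Choose $b\perp a$ with $|b|^2=|a|^2+\kappa^2$ and $b/|b|=\xi+O(N^{-3/4})$. Then $A(a,a)+A(b,b)\geq\omega/2$. So there is $\omega'$ with $\omega\lesssim\omega'\lesssim1$ such that $B=A-\omega'I$ satisfies
$$ B(a,a)+B(b,b)=0. $$
This is exactly the condition for the existence of a real symmetric matrix $B'$ with $B'b=Ba$ and $B'a=-Bb$, and we can take $|B'|\lesssim1$. With $\zeta=a+ib$ we have $\zeta\cdot\zeta=-\kappa^2$ and $(B+iB')\zeta=0$. Since $\hat g=I+O(|y|^2)$, the polynomial $\zeta\cdot y+\frac12(B+iB')(y,y)$ solves
$$ \hat g^{-1}(dS,dS)+\kappa^2=0 $$
up to $O(|y|^2)$, where $\hat g^{-1}$ is extended bilinearly.

The operator $\zeta\cdot\partial$ maps homogeneous polynomials of degree $j$ onto those of degree $j-1$, with a uniformly bounded right inverse. Adding terms of degrees $3,\dots,J$ successively, we get a polynomial $S$ with bounded coefficients that solves the equation up to $O(|y|^J)$.

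Consider the map sending a polynomial of degree at most $J$ without constant term to the Taylor polynomial of degree $J-1$ of the left-hand side. Its differential at $S$ is block triangular with diagonal blocks $2\zeta\cdot\partial$, so it has a bounded right inverse. By the implicit function theorem there is a polynomial $\tilde S=S+O(N^{-1})$, with $\tilde S(0)=0$, such that
$$ \mathcal R:=\hat g^{-1}(d\tilde S,d\tilde S)+\kappa^2+N^{-1}\Delta_{\hat g}\tilde S=O(|y|^J). $$
Thus $(\Delta_{\hat g}+N^2\kappa^2)e^{N\tilde S}=N^2\mathcal Re^{N\tilde S}$. Let $\chi$ be supported in the unit ball and equal to $1$ near $0$, and set
$$ U=e^{W(x)/h}\,\chi(N^{2/5}y)\,\re e^{N\tilde S(y)}. $$
On the support of $U$, both $N|y|^3$ and $N|a-e||y|$ are at most $1$. Since $F\leq W$, we have there
$$ \frac{W(x)}h+N\re\tilde S\leq\frac Wh-\tfrac12\omega'N|y|^2+O(1). $$
This gives the derivative bounds. Terms in which $\chi$ is differentiated gain a factor $\exp(-c\omega N^{1/5})$, which is smaller than every power of $h$. The derivatives of $\mathcal R$ of order $j$ are $O(N^{-2(J-j)/5})$ on the support. The bound on the error follows by taking $J$ large in terms of $s$.

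Finally, in the coordinates $y$ we have $e^{-W(x)/h}\mathcal JU(0)=(1,Na+O(1))$. Subtracting the vector for $a=e$ from the others leaves $(0,N^{1/4}e_k+O(1))$. This proves the last assertion.
\end{proof}

\step{Step 6. Superposition.}
By Sard's theorem, after adding to $v$ an arbitrarily small combination of $\cos y_1$ and $\sin y_1$, we may assume that $\mathcal Jv$ never vanishes. Choose $R'>2\Lambda R$ such that $1$ is not a Dirichlet eigenvalue of $B(0,R')\subset\R^n$. For small $h$ we can solve $(\Delta+\lambda)v_i=0$ in $B(x_i,R'h)$ with the boundary values of $v(\exp_{x_i}^{-1}(\cdot)/h)$. By elliptic estimates, $v_i(\exp_{x_i}(h\,\cdot))\to v$ in $C^\infty$, uniformly in $i$.

Let $\chi_i$ be a cutoff supported in the $i$-th lake and equal to $1$ on $B(x_i,(1-\delta)s_i)$. Let $\chi_*$ be supported in the tube and equal to $1$ for $\rho\geq\rho_1$. On the tube, $v_*=\re(x_1+ix_2)^d$ solves $(\Delta+\lambda)v_*=0$, and
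\begin{equation}\label{eq:top}
|\nabla v_*|^2=d^2(\rho^{2d-2}-v_*^2),\qquad|\mathcal Jv_*|\geq\rho^d.
\end{equation}
Take the packets of Lemma \ref{lem:packet} at all points of a maximal $h^{C}$-separated subset of $M'$, and list them as $U_\alpha$. Their number is polynomial in $1/h$. If $C$ is large, then the invertibility statement of the lemma holds at \emph{every} point of $M'$, for the $n+1$ packets of a nearest center. Put
$$ u=\chi_*v_*+\sum_ie^{w_i/h}\chi_iv_i+\sum_\alpha c_\alpha U_\alpha,\qquad|c_\alpha|\leq1. $$
Define $E=\max(e^{W/h},\rho^d)$ on the tube, $E=\max(e^{W/h},e^{w_i/h})$ on the $i$-th lake, and $E=e^{W/h}$ elsewhere.

Note that $hd=1+O(h)$. By the choice of $\rho_2$ and by (W3), the first two kinds of terms in $u$ are cut off only where their size is at most $e^{-h^{-\varepsilon}}e^{W/h}$, up to a constant. It follows that $\log E$ has Lipschitz constant at most $h^{-C}$, and that for $j\leq s$
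\begin{equation}\label{eq:upper}
|\nabla^ju|\lesssim h^{-C_j}E,\qquad|\nabla^j(\Delta+\lambda)u|\lesssim h^{s-C}E.
\end{equation}
Moreover $u=v_*$ for $\rho\geq\rho_4$, and (W3) gives
\begin{equation}\label{eq:shape}
e^{-w_i/h}u=v_i+o(1)\qquad\text{on }B(x_i,r_i).
\end{equation}

We claim that the coefficients can be chosen so that
\begin{equation}\label{eq:lower}
|\mathcal Ju|\gtrsim h^CE\qquad\text{on }M.
\end{equation}
Let $X=\{E\leq h^{-C'}e^{W/h}\}$, with $C'$ large. Then $X\subset M'$ for small $h$. Outside $X$ the packets are negligible and the relevant cutoff equals $1$. There \eqref{eq:lower} follows from \eqref{eq:top} or from $\mathcal Jv\neq0$.

Now take the $c_\alpha$ independent and uniform in $[-1,1]$. For $x\in X$, condition on all coefficients except the $n+1$ belonging to a nearest center. This gives, for $0<q<1$,
$$ \mathbb P\big(|\mathcal Ju(x)|\leq qE(x)\big)\lesssim(qh^{-C})^{n+1}. $$
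Choose a $qh^{C''}$-net in $X$ with $O((qh^{C''})^{-n})$ points. By \eqref{eq:upper}, if $C''$ is large and $|\mathcal Ju|>qE$ on the net, then $|\mathcal Ju|\geq qE/4$ on $X$. The probability of failure on the net is $\lesssim qh^{-C}$. This is less than $1$ when $q$ is a suitable fixed power of $h$, which proves \eqref{eq:lower}.

\step{Step 7. Correcting the metric.}
Put
$$ f=-\frac{(\Delta+\lambda)u}{u^2+|\nabla u|^2},\qquad A=1+fu,\qquad B=1+\frac{fu-\langle\nabla f,\nabla u\rangle-f\Delta u}{\lambda}. $$
Direct expansion shows that
$$ \dv(A\nabla u)+\lambda Bu=0. $$
We have $A=B=1$ for $\rho\geq\rho_4$. By \eqref{eq:upper} and \eqref{eq:lower}, both $A-1$ and $B-1$ are $O(h^{s-C_j})$ in $C^j$, for fixed $j$ and large $s$.

It remains to turn this weighted equation into a Laplace equation. Consider
$$ -\dv(A\nabla w)-\lambda Bw+\lambda A^{\frac n{n-2}}w^{\frac{n+2}{n-2}}=0. $$
The constants $1\pm C(\|A-1\|_\infty+\|B-1\|_\infty)$ are a supersolution and a subsolution, so there is a smooth solution $w$ between them. Elliptic estimates lose only powers of $\lambda$, and thus $w-1=O(h^{s-C_j})$ in $C^j$.

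Let $\tilde w=1+\chi(w-1)$, where the fixed cutoff $\chi$ equals $1$ near $M\setminus\{\rho>\rho_4\}$ and $0$ near $\{\rho\geq\rho_5\}$. Then $\tilde u=u/\tilde w$ satisfies
$$ \dv(\tilde A\nabla\tilde u)+\lambda\tilde B\tilde u=0,\qquad\tilde A=A\tilde w^2,\quad\tilde B=B\tilde w^2+\lambda^{-1}\tilde w\dv(A\nabla\tilde w). $$
Outside a compact subset of the shell $\{\rho_4<\rho<\rho_5\}$ we have $\tilde B=\tilde A^{n/(n-2)}$. Define
$$ g'=\frac{\tilde B}{\tilde A}\,g\ \text{ on }\R\nabla\tilde u,\qquad g'=(\tilde A\tilde B)^{\frac1{n-1}}\,g\ \text{ on }(\nabla\tilde u)^\perp, $$
keeping these two subspaces orthogonal. Where $\tilde B=\tilde A^{n/(n-2)}$ the two factors agree, so $g'$ is a smooth conformal metric there, also at critical points of $\tilde u$. On the shell, \eqref{eq:top} gives $|\nabla\tilde u|\gtrsim\rho^d/h$. So the direction of $\nabla\tilde u$ is smooth there, with derivatives bounded by powers of $1/h$.

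Hence $g'$ is smooth and $g'-g=O(h^{s-C_j})$ in $C^j$. Its volume form is $\tilde B$ times that of $g$, and $\tilde B\nabla_{g'}\tilde u=\tilde A\nabla_g\tilde u$. Therefore
$$ \Delta_{g'}\tilde u+\lambda\tilde u=0. $$
Choose $s$ large and then $h$ small. Then $g'$ lies in the given neighborhood of $g$, and $g'\in\G$ because $g'=g$ for $\rho\geq\rho_5$. By \eqref{eq:shape}, $\tilde u$ has the required shape, with $a_i=e^{-w_i/h}$.

\step{Step 8. Simplicity.}
Suppose that $\phi$ is an eigenfunction of $g'$ with eigenvalue $\lambda$ that is not a multiple of $\tilde u$. Take a small ball $O\Subset\{\rho_5<\rho<1\}$, where $\tilde u=v_*$, and let $P$ be the orthogonal projection onto $(\nabla\tilde u)^\perp$.

The field $Z=P\nabla\phi$ does not vanish identically on $O$. Otherwise $\phi=\Phi(\tilde u)$ on a smaller ball, and
$$ \Phi''(\tilde u)|\nabla\tilde u|^2=\lambda\big(\tilde u\,\Phi'(\tilde u)-\Phi(\tilde u)\big). $$
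By \eqref{eq:top}, $|\nabla\tilde u|$ is not a function of $\tilde u$ on any open subset of $O$. So $\Phi''=0$, and $\phi$ is locally a multiple of $\tilde u$. This contradicts unique continuation.

Choose $0\leq\chi\in C_c^\infty(O)$ with $\chi Z\not\equiv0$, and put
$$ T=\chi\Big(Z\otimes Z-\frac{|Z|^2}{n-1}P\Big). $$
This endomorphism is symmetric and trace-free, and it annihilates $\nabla\tilde u$. The metrics $g'(e^{rT}\cdot,\cdot)$ thus all have the same volume form, and all have $\tilde u$ as an eigenfunction with eigenvalue $\lambda$. The derivative at $r=0$ of the Dirichlet energy of $\phi$ is
$$ -\frac{n-2}{n-1}\int\chi|Z|^4\neq0. $$
By first-order perturbation theory, the multiplicity of $\lambda$ is strictly smaller for small $r\neq0$. Repeating this finitely many times, in disjoint balls and with small parameters, makes $\lambda$ simple. The function $\tilde u$ is unchanged, and the metric stays in $\G$ and in the given neighborhood. \qed

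\subsection{Proof of Corollary \ref{cor}}
\begin{proof}
Let $e_1,e_2,e_3\in\R^2$ be unit vectors with sum zero. The regular hexagon $\Omega=\{|x\cdot e_j|<1,\ j=1,2,3\}$ has area $2\sqrt3$. For the polynomial $f=\prod_j(1-(x\cdot e_j)^2)$, the means of $f^2$ and $|\nabla f|^2$ over $\Omega$ are $0.2393\ldots$ and $1.3037\ldots$. Hence $\mu(\Omega)<5.45$, and
$$ \mu(\Omega)\,|\Omega|<18.9<\frac{2\pi^2}{1.04}. $$
Take the product of $\lfloor n/2\rfloor$ hexagons, each scaled to have eigenvalue $2/n$, and, if $n$ is odd, an interval of length $\pi\sqrt n$. This set tiles $\R^n$, has first eigenvalue $1$, and has volume less than $(1.04)^{-\lfloor n/2\rfloor}(\pi\sqrt n)^n$. Dilating it slightly, we get
$$ D_n\geq(1.04)^{\lfloor n/2\rfloor}(\pi\sqrt n)^{-n}, $$
which is $\gamma_n\geq(1.04)^{\lfloor n/2\rfloor}\beta_n$. Now apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
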